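# Infinite chains of admissible subcategories, and phantoms on flag varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** We disprove Kuznetsov's Noetherian conjecture, the finiteness half of the Jordan–Hölder problem for derived categories. Over any field of characteristic zero, the derived category of a smooth projective variety can contain infinitely many nonzero, pairwise orthogonal admissible subcategories. This happens for all complete flag varieties of sufficiently large rank, for some toric Fano varieties, and for large tensor powers of the algebra of upper triangular 2×2 matrices. In particular, homogeneous spaces can contain phantoms, contrary to a conjecture of Kuznetsov and Polishchuk.

## 1. Introduction

A Jordan–Hölder theorem says that the process of decomposing an object terminates, and that the resulting factors are unique. Angeleri Hügel, Koenig and Liu [AKL] proved such a theorem for recollements of derived categories of piecewise hereditary algebras.

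Uniqueness is now known to fail in general. For algebras see [AKLY, Ka], and for semiorthogonal decompositions of varieties see [BGS, Ku2, HW].

Termination is automatic if all factors must be derived categories of finite-dimensional algebras, because the rank of $K_0$ drops at each step. For arbitrary recollements of a smooth proper category, that is, for admissible subcategories, it has remained open.

**Noetherian conjecture** (Kuznetsov [Ku3, Conjecture 2.15]; see also [Ku1, §9], [BGS, Definition 2.2], [Pi]). *If $X$ is smooth and projective, every decreasing chain of admissible subcategories of $D^b(X)$ stabilizes.*

A *phantom* is a nonzero admissible subcategory whose $K_0$ and Hochschild homology vanish. For a variety with a full exceptional collection, the conjecture holds if there are no phantoms. The best previous results are the following.

- Pirozhkov [Pi] proved that del Pezzo surfaces have no phantoms. The same was conjectured for homogeneous spaces ([KP, Remark 1.7]; see the introduction of [Pi]).
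- The first phantoms were found in [GO, BGKS]. Krah [Kr] found one on a rational surface, and Liu and Shen [LiS] found phantoms for quivers with three vertices.
- Ma, Xiong and Yang [MXY] found infinitely many inequivalent phantoms on a single surface. This does not provide an infinite chain, which requires an infinite semiorthogonal family.

### Results

Throughout, $k$ is a field of characteristic zero. Let $\mathrm{Fl}_N$ be the variety of complete flags in $k^N$, let $\mathbb F_1$ be the blow-up of $\mathbb P^2$ at a rational point, and let $T_2$ be the algebra of upper triangular $2\times2$ matrices. Consider the categories

$$D^b(\mathrm{Fl}_N),\qquad D^b(\mathbb F_1^{\,N}),\qquad D^b(\operatorname{mod}T_2^{\otimes N}).\tag{$*$}$$

Two subcategories are *orthogonal* if all morphisms between them vanish, in both directions and all degrees.

**Theorem A.** *For all sufficiently large $N$, each category in $(*)$ has the following properties.*

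1. *It contains infinitely many pairwise orthogonal phantoms. Hence it has infinite strictly increasing and infinite strictly decreasing chains of admissible subcategories.*
2. *It has an exceptional collection that is not full, although its length equals the rank of $K_0$.*

So both conjectures above are false. Theorem A follows from the existence of one phantom and two independent general results. An *embedding* means a fully faithful exact functor induced by a dg quasi-functor. An *exceptional category* means a proper pretriangulated dg category with a full exceptional collection.

**Theorem B (replication).** *Let $P$ be a smooth proper dg algebra whose diagonal bimodule has class zero in $K_0(P\otimes P^{op})$. There is a smooth proper dg category $\mathcal T$ that has a semiorthogonal decomposition into 36 copies of $\operatorname{per}P$, and that contains infinitely many pairwise orthogonal admissible copies of $\operatorname{per}P$. If $\operatorname{per}P$ embeds in an exceptional category, so does $\mathcal T$.*

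**Theorem C (universality).** *Let $\mathcal C$ be an exceptional category defined over $\mathbb Q$. For all sufficiently large $N$, it embeds in each category in $(*)$, with orthogonal complement generated by an exceptional collection.*

Orlov [O2, Theorem 5.8] embedded every exceptional category in the derived category of a variety constructed from that category. In Theorem C the targets are fixed in advance.

The proofs give no useful bound on $N$, and they do not apply to projective spaces. Theorem A shows that successive decomposition need not terminate. It does not exclude that some other sequence of decompositions terminates.

### Idea of the proof

We construct infinitely many modules $Z_n$ over one finite-dimensional algebra. A localization of its bimodule category contains an idempotent whose value on the pair $(Z_m,Z_n)$ is $\delta_{mn}$. This idempotent yields a gluing bimodule $K$ that turns the $Z_n$ into orthogonal exceptional objects.

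The bimodule $K$ does not come from a perfect one, since the infinite identity matrix has infinite rank. By the theorem of Thomason and Neeman, however, the only obstruction lies in $K_0$. Tensoring with $P$ removes it. The idempotent plays a role analogous to that of the Kazhdan projections in [HLS].

## 2. Tools

Modules are left modules, and unadorned tensor products are over $k$. For a dg algebra $B$, write $D(B)$ for its derived category, $\operatorname{per}B$ for the perfect modules, and $B^e=B\otimes B^{op}$. The algebra $B$ is *proper* if its total cohomology is finite-dimensional, and *smooth* if $B\in\operatorname{per}B^e$.

**2.1. Smooth proper algebras** [TV, LS, O2]. Smooth proper dg algebras are closed under opposites and tensor products. Let $B$ be one.

- A $B$-module is perfect if and only if its total cohomology is finite-dimensional.
- Every admissible subcategory of $\operatorname{per}B$ has the form $\operatorname{per}B'$ with $B'$ smooth and proper.
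- If $B'$ is smooth and proper, every embedding $\operatorname{per}B'\to\operatorname{per}B$ has admissible image.

Exceptional categories are smooth and proper.

**2.2. Gluing** [KL, §4], [LS, Theorem 3.24]. For dg algebras $B_1,B_2$ and a $B_1$-$B_2$-bimodule $K$, put

$$\Gamma=\begin{pmatrix}B_1&K\\0&B_2\end{pmatrix}.$$

Then $\operatorname{per}\Gamma$ has a semiorthogonal decomposition into $\operatorname{per}B_1$ and $\operatorname{per}B_2$. If $B_1,B_2$ are smooth and proper and $K$ is a perfect bimodule, then $\Gamma$ is smooth and proper.

A dg $\Gamma$-module is a triple $E=(X_1,X_2,f)$, where $X_i$ is a $B_i$-module and $f:K\to\operatorname{Hom}_k(X_2,X_1)$ is a map of dg bimodules. For a second module $E'=(X_1',X_2',f')$ there is an exact triangle

$$\operatorname{RHom}_\Gamma(E,E')\to\bigoplus_{i=1,2}\operatorname{RHom}_{B_i}(X_i,X_i')\to\operatorname{RHom}_{B_1\otimes B_2^{op}}\big(K,\operatorname{Hom}_k(X_2,X_1')\big).\tag{1}$$

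The second map is $(g_1,g_2)\mapsto g_1f-f'g_2$. The triangle is compatible with restriction along bimodule maps $\widetilde K\to K$. It comes from the exact sequence

$$0\to\Gamma e_1\otimes_{B_1}K\otimes_{B_2}e_2\Gamma\to\bigoplus_i\Gamma e_i\otimes_{B_i}e_i\Gamma\to\Gamma\to0.$$

**2.3. Localization and lifting** [N, Theorem 2.1], [Th, Theorem 2.1]. Let $R$ be a dg algebra and $\mathcal N$ a class of perfect modules. Put

$$\mathcal L=\{W\in D(R):\operatorname{RHom}(M,W)=0\text{ for all }M\in\mathcal N\}.$$

This is a triangulated subcategory closed under direct sums and summands. Its inclusion has a left adjoint $L$. Let $\mathcal L^c$ be the thick subcategory generated by $LR$.

*If $X\in\mathcal L^c$ has class zero in $K_0(\mathcal L^c)$, then $X\cong L\widetilde X$ for a perfect $R$-module $\widetilde X$.* In particular, there is a morphism $\widetilde X\to X$ inducing

$$\operatorname{RHom}(X,W)\cong\operatorname{RHom}(\widetilde X,W)\qquad\text{for all }W\in\mathcal L.$$

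## 3. A family of modules

Take the quiver with vertices $U,V,\bar V$ and arrows

$$x,h:V\to V,\qquad v,a:U\to V,\qquad w:V\to U,\qquad \nu:U\to U,$$
$$\bar x,\bar h:\bar V\to\bar V,\qquad \bar v,\bar a:\bar V\to U,\qquad \bar w:U\to\bar V,\qquad \bar\nu:U\to U.$$

Paths are composed like functions. Let $A$ be the path algebra modulo the ten relations

$$\begin{aligned}
&hx=2xh,&&hv=v,&&wh=\nu w,&&a=v+xa,&&wa=1_U,\\
&\bar x\bar h=2\bar h\bar x,&&\bar v\bar h=\bar v,&&\bar h\bar w=\bar w\bar\nu,&&\bar a=\bar v+\bar a\bar x,&&\bar a\bar w=1_U.
\end{aligned}\tag{2}$$

The second row is the transpose of the first.

For $n\ge1$ define an $A$-module $Y_n$. At $U$ put $k$, and at $V$ put the space with basis $b_0,\dots,b_n$. With $b_{n+1}=0$, set

$$xb_j=b_{j+1},\quad hb_j=2^jb_j,\quad v(1)=b_0,\quad a(1)=\sum_jb_j,\quad wb_j=\delta_{jn},\quad \nu=2^n.$$

At $\bar V$ put the dual space, and let the barred arrows act by the transposed maps. The relations (2) hold.

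**Lemma 3.1.** $\operatorname{End}_A(Y_n)=k$ *and* $\operatorname{Ext}^1_A(Y_n,Y_n)=0$.

*Proof.* The space at $V$ is generated by the space at $U$. So an endomorphism vanishing at $U$ vanishes at $V$. By transposition it also vanishes at $\bar V$. This proves the first claim.

A self-extension is a deformation of $Y_n$ over $k[\varepsilon]$, where $\varepsilon^2=0$, that is free at each vertex. Lift the basis vector at $U$ to a vector $u$, and put $b_j=x^jvu$. Then $b_0,\dots,b_n$ is a $k[\varepsilon]$-basis at $V$. The relations give $hb_j=2^jb_j$ for every $j\geq 0$. Since $h-2^{n+1}$ is invertible, $b_{n+1}=0$. Therefore $au=(1-x)^{-1}vu=\sum b_j$.

Next, $(\nu-2^j)wb_j=0$ and $\nu\equiv2^n\pmod\varepsilon$. Hence $wb_j=0$ for $j<n$. The relation $wa=1$ gives $wb_n=u$, and then $\nu=2^n$.

Thus the unbarred arrows have their undeformed matrices in this basis. Apply the same argument to the transposes of the barred arrows, starting with the vector dual to $u$. This shows that the deformation is trivial. ∎

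We now pass to a finite-dimensional algebra by a Beilinson-type construction. Let $\Lambda_0$ have the nine vertices $(i,l)$, where $i\in\{U,V,\bar V\}$ and $l\in\{0,1,2\}$. For $l=0,1$ it has arrows $z:(i,l)\to(i,l+1)$, and an arrow $c:(i,l)\to(j,l+1)$ for each arrow $c:i\to j$ of $A$. Its relations all go from level 0 to level 2. They are:

- $zc=cz$, for each arrow $c$ of $A$;
- the relations (2), with each path padded on the right by $z$'s to length two. For example, $az=vz+xa$ and $wa=zz$.

These quadratic relations are linearly independent. The $\Lambda_0$-modules on which all arrows $z$ are bijective form an extension-closed full subcategory equivalent to the category of $A$-modules. We regard $Y_n$ as a $\Lambda_0$-module in this way.

**Lemma 3.2.** $\operatorname{RHom}_{\Lambda_0}(Y_n,Y_n)=k$.

*Proof.* The quiver has no path of length three, so $\Lambda_0$ has global dimension at most two. By Lemma 3.1, it suffices to show that the Euler characteristic is $1$.

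Let $y_i$ be the dimension of $Y_n$ at $i$, and put $d=n+1$. Summing over the vertices, arrows and relations of $A$ gives

$$S_0=\sum_i y_i^2=1+2d^2,\qquad S_1=\sum_{c:i\to j}y_iy_j=2(2d^2+3d+1),$$
$$S_2=\sum_{r:i\to j}y_iy_j=2(d^2+3d+1).$$

The corresponding sums for $\Lambda_0$ are $3S_0$, $2(S_0+S_1)$ and $S_1+S_2$. The Euler characteristic is their alternating sum, which is $S_0-S_1+S_2=1$. ∎

Let $\Lambda_1$ be the Kronecker algebra, with arrows $s,t$. Let $O_n$ be its module of dimension vector $(1,1)$ with $s=1$ and $t=2^n$. Put

$$\Lambda=\Lambda_0\otimes\Lambda_1,\qquad Z_n=Y_n\otimes O_n.$$

The quiver of $\Lambda$ has 18 vertices and no oriented cycles. So $\operatorname{per}\Lambda$ has a full exceptional collection of length 18. The $\Lambda$-modules on which all arrows $z$ and $s$ are bijective are the $A[t]$-modules, where $t$ is central.

The $O_n$ correspond to distinct points of $\mathbb P^1$. The Künneth formula therefore gives

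$$\operatorname{RHom}_\Lambda(Z_n,Z_m)=\begin{cases}k\oplus k[-1]&m=n,\\0&m\ne n.\end{cases}\tag{3}$$

A generator $\gamma_n$ of $\operatorname{Ext}^1(Z_n,Z_n)$ is given by the deformation $t=2^n+\varepsilon$.

## 4. An idempotent that detects the diagonal

Put $R=\Lambda\otimes\Lambda$ and $W_{mn}=Z_m\otimes Z_n$. Apply 2.3 to

$$\mathcal N=\{M\in\operatorname{per}R:\operatorname{RHom}(M,W_{mn})=0\text{ for all }m,n\}.$$

We obtain $\mathcal L$, $L$ and $\mathcal L^c$, and every $W_{mn}$ lies in $\mathcal L$. For a vertex idempotent $e$ of $R$, consider the functor

$$\Phi_e:\mathcal L\to\mathrm{Vect}_k,\qquad\Phi_e(W)=eH^0(W)=\operatorname{Hom}(L(Re),W).$$

**Lemma 4.1.** *A natural transformation $\Phi_e\to\Phi_{e'}$ that is bijective on every $W_{mn}$ is an isomorphism.*

*Proof.* By Yoneda's lemma it comes from a morphism $L(Re')\to L(Re)$. Let $X\in\mathcal L^c$ be the cone. Each $W_{mn}$ is concentrated in degree zero, so the hypothesis gives $\operatorname{RHom}(X,W_{mn})=0$.

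The object $X\oplus X[1]$ has class zero, so it is isomorphic to $LM$ for a perfect $M$. Then $M\in\mathcal N$. Hence $LM=0$ and $X=0$. ∎

In particular, the arrows $z$ and $s$ of either tensor factor act bijectively on $H^0(W)$ for every $W\in\mathcal L$. So $H^0(W)$ is functorially an $A[t]\otimes A[t]$-module.

Write $\Phi_{UU},\Phi_{VV},\Phi_{\bar V\bar V}$ for its components at the indicated pairs of vertices. Each is one of the functors $\Phi_e$. For $c\in A[t]$ write $c_1=c\otimes1$ and $c_2=1\otimes c$.

**Proposition 4.2.** *There is a natural idempotent endomorphism $\pi$ of $\Phi_{UU}$ that acts on $\Phi_{UU}(W_{mn})=k$ as $\delta_{mn}$.*

*Proof.* On $\Phi_{VV}$ put $\mathbf x=x_1x_2$ and $\mathbf h=h_1-h_2$. The operator $\mathbf x$ is nilpotent on each $W_{mn}$. By Lemma 4.1, both $1-\mathbf x$ and $1-2\mathbf x$ are invertible. The same holds for $\bar{\mathbf x}=\bar x_1\bar x_2$. Define endomorphisms of $\Phi_{UU}$ by

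$$\rho=w_1w_2(1-\mathbf x)^{-1}v_1v_2,\qquad\bar\rho=\bar v_1\bar v_2(1-\bar{\mathbf x})^{-1}\bar w_1\bar w_2.$$

Expanding the geometric series shows that both act on $W_{mn}$ as $\sum_j\delta_{jm}\delta_{jn}=\delta_{mn}$.

The relations (2) give

$$(\nu_1-\nu_2)w_1w_2=w_1w_2\mathbf h,\qquad\mathbf h(1-\mathbf x)=(1-2\mathbf x)\mathbf h,\qquad\mathbf hv_1v_2=0.$$

Therefore, on all of $\mathcal L$,

$$(\nu_1-\nu_2)\rho=w_1w_2(1-2\mathbf x)^{-1}\mathbf hv_1v_2=0.$$

The transposed calculation gives $\bar\rho(\bar\nu_1-\bar\nu_2)=0$. Put

$$\xi=\rho\bar\rho,\qquad\eta=(\bar\nu_1-\bar\nu_2)(\nu_1-\nu_2).$$

Then $\xi\eta=\eta\xi=0$. On $W_{mn}$, the sum $\xi+\eta$ acts as $\delta_{mn}+(2^m-2^n)^2$, which is nonzero. By Lemma 4.1, $\xi+\eta$ is invertible.

Set $\pi=\xi(\xi+\eta)^{-1}$. Then $\pi(1-\pi)=\xi\eta(\xi+\eta)^{-2}=0$, and $\pi$ has the stated values. ∎

Idempotents split in $\mathcal L^c$. So there is an object $\Delta\in\mathcal L^c$ with $\operatorname{Hom}(\Delta,-)=\pi\Phi_{UU}$ on $\mathcal L$.

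Put $\theta_i=t_i-\nu_i$ for $i=1,2$. The natural transformation

$$(\pi\theta_1,\pi\theta_2):\pi\Phi_{UU}\to(\pi\Phi_{UU})^{\oplus2}$$

corresponds to a morphism $\Delta^{\oplus2}\to\Delta$. Let $K\in\mathcal L^c$ be its cone, represented by a semi-free $R$-module.

If $W\in\mathcal L$ is concentrated in degree zero, then so is $\operatorname{RHom}(\Delta,W)$. Hence $\operatorname{RHom}(K,W)$ lies in degrees 0 and 1, and there is a natural exact sequence

$$0\to\operatorname{Hom}(K,W)\to\pi\Phi_{UU}(W)\xrightarrow{(\pi\theta_1,\pi\theta_2)}\pi\Phi_{UU}(W)^{\oplus2}\to\operatorname{Ext}^1(K,W)\to0.\tag{4}$$

Both $\theta_i$ vanish on $W_{mn}$. Thus

$$\operatorname{RHom}_R(K,W_{mn})=\begin{cases}k\oplus k^2[-1]&m=n,\\0&m\ne n.\end{cases}\tag{5}$$

Choose a dg module map $f_n:K\to W_{nn}$ representing a nonzero class.

Regard $K$ as a $\Lambda$-$\Lambda^{op}$-bimodule, and note that $W_{mn}=\operatorname{Hom}_k(Z_n^*,Z_m)$. We obtain a dg algebra and dg modules

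$$\Gamma=\begin{pmatrix}\Lambda&K\\0&\Lambda^{op}\end{pmatrix},\qquad E_n=(Z_n,Z_n^*,f_n).$$

**Proposition 4.3.** *The complex $\operatorname{RHom}_\Gamma(E_n,E_m)$ is $k$ if $m=n$, and is zero otherwise.*

*Proof.* For $m\ne n$, use (1), (3) and (5).

Let $m=n$, and consider the second map of (1) on cohomology. In degree zero it is the surjection $k^2\to k$ given by $(\alpha,\beta)\mapsto(\alpha-\beta)f_n$. In degree one it is a map $k^2\to k^2$. Up to signs, it sends the two basis vectors to $(\gamma_n\otimes1)f_n$ and $(1\otimes\gamma_n)f_n$. It suffices to show that these are linearly independent.

The class $\alpha(\gamma_n\otimes1)+\beta(1\otimes\gamma_n)$ is represented by the self-extension $W'=W_{nn}\otimes k[\varepsilon]$ with

$$t_1=2^n+\alpha\varepsilon,\qquad t_2=2^n+\beta\varepsilon,$$

and all other operators undeformed. As an extension of objects of $\mathcal L$, the module $W'$ lies in $\mathcal L$. On $\Phi_{UU}(W')=k[\varepsilon]$ we have $\eta=0$, so $\pi=1$. Also $\theta_1=\alpha\varepsilon$ and $\theta_2=\beta\varepsilon$.

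Suppose that this class composes with $f_n$ to zero. Then $f_n$ lifts to a morphism $K\to W'$. By the naturality of (4), the lift gives an element of $k[\varepsilon]$ that is nonzero modulo $\varepsilon$ and is killed by $\alpha\varepsilon$ and $\beta\varepsilon$. Hence $\alpha=\beta=0$. ∎

## 5. Proof of Theorem B

**Step 1: a perfect replacement for $K\otimes P$.** Apply 2.3 to the dg algebra $R\otimes P^e$ and the perfect modules $M\otimes P^e$, for $M\in\mathcal N$. By adjunction, the resulting subcategory $\mathcal L_P$ consists of the modules whose restriction to $R$ lies in $\mathcal L$.

The module $LR\otimes P^e$ lies in $\mathcal L_P$, because its restriction is a direct sum of shifts of $LR$. For $W\in\mathcal L_P$ we have

$$\operatorname{RHom}_{R\otimes P^e}(LR\otimes P^e,W)=\operatorname{RHom}_R(LR,W)\cong\operatorname{RHom}_{R\otimes P^e}(R\otimes P^e,W).$$

So $LR\otimes P^e$ is the localization of the free module. Since $K\in\mathcal L^c$, we get an exact functor

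$$K\otimes-:\operatorname{per}P^e\to\mathcal L_P^c.$$

The diagonal bimodule $P$ is perfect and has class zero. Hence $K\otimes P$ lies in $\mathcal L_P^c$ and has class zero there. By 2.3 there are a **perfect** $R\otimes P^e$-module $\widetilde K$ and a morphism $\varphi:\widetilde K\to K\otimes P$ inducing

$$\operatorname{RHom}(K\otimes P,W)\cong\operatorname{RHom}(\widetilde K,W)\qquad\text{for all }W\in\mathcal L_P.\tag{6}$$

Take $\widetilde K$ semi-free, so that $\varphi$ is a map of dg modules.

**Step 2: the category.** Put

$$\widetilde\Gamma=\begin{pmatrix}\Lambda\otimes P&\widetilde K\\0&\Lambda^{op}\otimes P\end{pmatrix},\qquad\mathcal T=\operatorname{per}\widetilde\Gamma.$$

By 2.2, $\widetilde\Gamma$ is smooth and proper, and $\mathcal T$ has a semiorthogonal decomposition into $18+18$ copies of $\operatorname{per}P$.

The map $\varphi$ induces a dg algebra homomorphism $\widetilde\Gamma\to\Gamma\otimes P$. By restriction, $E_n\otimes P$ is a $\widetilde\Gamma$-$P$-bimodule. Its total cohomology is finite-dimensional, so it is perfect over $\widetilde\Gamma$. It therefore defines a functor

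$$F_n=(E_n\otimes P)\otimes_P^{\mathbf L}-:\operatorname{per}P\to\mathcal T.$$

**Step 3: full faithfulness and orthogonality.** Compare the triangles (1) for the pair $E_n\otimes P$, $E_m\otimes P$ over $\Gamma\otimes P$ and over $\widetilde\Gamma$. Their middle terms are equal. The map between their third terms is $\operatorname{RHom}(\varphi,W)$, where

$$W=\operatorname{Hom}_k(Z_n^*\otimes P,Z_m\otimes P)=W_{mn}\otimes\operatorname{End}_k(P).$$

In $D(R)$, this is a direct sum of shifts of $W_{mn}$. So $W\in\mathcal L_P$, and (6) applies. Consequently,

$$\operatorname{RHom}_{\widetilde\Gamma}(F_nP,F_mP)\cong\operatorname{RHom}_{\Gamma\otimes P}(E_n\otimes P,E_m\otimes P)\cong\operatorname{RHom}_\Gamma(E_n,E_m)\otimes P.$$

The last isomorphism uses adjunction and the properness of $P$.

By Proposition 4.3, this complex vanishes for $m\ne n$. For $m=n$, the map induced by $F_n$ on endomorphisms is $p\mapsto\mathrm{id}\otimes p$, which is a quasi-isomorphism. Since $P$ generates $\operatorname{per}P$, the $F_n$ are embeddings with pairwise orthogonal images. The images are admissible by 2.1.

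**Step 4: the last assertion.** Suppose that $\operatorname{per}P$ embeds in an exceptional category $\operatorname{per}B$, by a $B$-$P$-bimodule $G$. Put $G^\vee=\operatorname{RHom}_B(G,B)$. Full faithfulness says that $G^\vee\otimes_B^{\mathbf L}G\cong P$ as bimodules. Define

$$\widehat K=G\otimes_P^{\mathbf L}\widetilde K\otimes_P^{\mathbf L}G^\vee,\qquad\widehat\Gamma=\begin{pmatrix}\Lambda\otimes B&\widehat K\\0&\Lambda^{op}\otimes B\end{pmatrix}.$$

The bimodule $\widehat K$ is perfect, and both diagonal algebras have full exceptional collections. So $\operatorname{per}\widehat\Gamma$ is an exceptional category.

Consider its objects $G_i=\widehat\Gamma e_i\otimes_B^{\mathbf L}G$, for $i=1,2$. Their derived endomorphism algebras, acting on the right, are $\Lambda\otimes P$ and $\Lambda^{op}\otimes P$. Moreover $\operatorname{RHom}(G_2,G_1)=0$, and as bimodules

$$\operatorname{RHom}(G_1,G_2)\cong G^\vee\otimes_B^{\mathbf L}\widehat K\otimes_B^{\mathbf L}G\cong\widetilde K.$$

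Thus $G_1\oplus G_2$ has derived endomorphism algebra quasi-isomorphic to $\widetilde\Gamma$. It generates a copy of $\mathcal T$. ∎

## 6. Proof of Theorem C

It suffices to work over $\mathbb Q$ and then extend scalars.

Call an embedding of exceptional categories *extendable* if the orthogonal complement of its image has a full exceptional collection. By mutations, this is equivalent to saying that one, or every, full exceptional collection of the source becomes a subcollection of a full exceptional collection of the target. Composites of extendable embeddings are extendable.

### 6.1. Embedding in the derived category of a poset

For a finite poset $I$, let $D^b(I)$ be the bounded derived category of covariant functors from $I$ to finite-dimensional vector spaces. The indecomposable projective $\Pi_i$ has value $\mathbb Q$ at every $j\ge i$, and zero elsewhere.

Write $\widetilde C(\Sigma)$ for the augmented rational chain complex of a simplicial complex $\Sigma$. The empty face is in homological degree $-1$.

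**Lemma 6.1.** *For every $M\in D^b(I)$ there are a finite simplicial complex $\Sigma$, nonempty subcomplexes $\Sigma_i$ with $\Sigma_i\subseteq\Sigma_j$ for $i\le j$, and an integer $m$, such that $\widetilde C(\Sigma_\bullet)\cong M[m]$ in $D^b(I)$.*

*Proof.* The zero object is realized by a point. Every object is a bounded complex of projectives, so it is obtained from zero by finitely many cones of morphisms $c:\Pi_i[d]\to M$. Suppose that $M$ is realized. We realize the cone of $c$.

The morphism $c$ is a class in $\widetilde H_{d+m}(\Sigma_i;\mathbb Q)$. Suspending all the complexes increases $m$ by one. By Serre's theorem [Se], the Hurewicz map from rational stable homotopy to reduced rational homology is an isomorphism. So, after enough suspensions, a nonzero multiple of $c$ is the Hurewicz class of a map $g:S^{d+m}\to|\Sigma_i|$.

Let $\Theta$ be a simplicial mapping cone of a simplicial approximation to $g$, containing $\Sigma_i$ as a full subcomplex. Glue it to $\Sigma$ along $\Sigma_i$. Put $\Sigma_j'=\Sigma_j\cup\Theta$ for $j\ge i$, and $\Sigma'_j=\Sigma_j$ otherwise. Then

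$$\widetilde C(\Sigma'_\bullet)/\widetilde C(\Sigma_\bullet)=\Pi_i\otimes C(\Theta,\Sigma_i)\cong\Pi_i[d+m+1].$$

The connecting morphism is given by the Hurewicz class of $g$. Rescaling a morphism by a nonzero scalar does not change its cone. Hence $\widetilde C(\Sigma'_\bullet)\cong\operatorname{Cone}(c)[m]$. ∎

**Proposition 6.2.** *Every exceptional category over $\mathbb Q$ has an extendable embedding in $D^b(I)$ for some finite poset $I$.*

*Proof.* We use induction on the length of a full exceptional collection. For length one, take a point.

Write the category as $\langle E,\mathcal C\rangle$, where $E$ is the first object of the collection. By induction, $\mathcal C$ is extendably embedded in some $D^b(I)$.

Since $\mathcal C$ is admissible, there is a morphism $E\to M$ with $M\in\mathcal C$ that induces $\operatorname{RHom}(M,X)\cong\operatorname{RHom}(E,X)$ for all $X\in\mathcal C$. The pair $(\mathcal C,M)$ determines $\langle E,\mathcal C\rangle$. Indeed, if $G$ generates $\mathcal C$, then $G\oplus E$ has derived endomorphism algebra quasi-isomorphic to

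$$\begin{pmatrix}\operatorname{REnd}(G)&\operatorname{RHom}(M,G)\\0&\mathbb Q\end{pmatrix}.\tag{7}$$

Realize $M$ as in Lemma 6.1. Let $J$ be the poset of faces of $\Sigma$, including the empty face. Extend the orders on $J$ and $I$ to $I'=J\sqcup I$ by declaring $\sigma<i$ when $\sigma\in\Sigma_i$.

Extension by zero preserves the projectives $\Pi_i$, so it embeds $D^b(I)$ in $D^b(I')$. The simple modules $S_\sigma$, for $\sigma\in J$, form an exceptional collection when ordered by dimension. We have

$$D^b(I')=\big\langle(S_\sigma)_{\sigma\in J},\,D^b(I)\big\rangle.\tag{8}$$

For $p\in I'$, let $\Omega(p)$ be the augmented chain complex of the simplicial complex $\{\sigma\in J:\sigma\le p\}$. Then $\Omega$ is a complex of direct sums of the projectives $\Pi_\sigma$ with $\sigma\in J$. So $\operatorname{RHom}(\Omega,X)=0$ for $X\in D^b(I)$.

The value of $\Omega$ at the empty face is $\mathbb Q[-1]$. Its value at every other face is acyclic. Its restriction to $I$ is $M[m]$. We therefore have a triangle

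$$M[m]\to\Omega\to S_\varnothing[-1]\to M[m+1].$$

Put $E'=S_\varnothing[-m-2]$. The resulting morphism $E'\to M$ induces $\operatorname{RHom}(M,X)\cong\operatorname{RHom}(E',X)$ for all $X\in D^b(I)$. By (7), $\langle E',\mathcal C\rangle\simeq\langle E,\mathcal C\rangle$. By (8) and the induction hypothesis, this embedding is extendable. ∎

### 6.2. From posets to cubes and toric varieties

The algebra $T_2^{\otimes N}$ is the incidence algebra of the poset of subsets of $\{1,\dots,N\}$. For $N\ge|I|$, the map $i\mapsto\{j:j\le i\}$ identifies $I$ with a full subposet. The corresponding projectives are part of the full exceptional collection of all indecomposable projectives. They generate a copy of $D^b(I)$. Thus $D^b(I)$ embeds extendably in $D^b(\operatorname{mod}T_2^{\otimes N})$.

On $\mathbb F_1$, let $E$ be the exceptional curve and $H$ the pullback of a line. The collection $(\mathcal O,\mathcal O(E),\mathcal O(H),\mathcal O(2H))$ is full and exceptional. Its first two objects have derived endomorphism algebra $T_2$. External tensor products give an extendable embedding of $D^b(\operatorname{mod}T_2^{\otimes N})$ in $D^b(\mathbb F_1^{\,N})$.

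### 6.3. From cubes to flag varieties

It remains to embed $D^b(\operatorname{mod}T_2^{\otimes N})$ extendably in $D^b(\mathrm{Fl}_n)$ for every $n\ge3N$.

Let $\mathcal F_\bullet$ be the tautological flag, and put $\ell_j=\mathcal F_j/\mathcal F_{j-1}$. For $1\le i\le N$ and $S\subseteq\{1,\dots,N\}$, define

$$\omega_i=\ell_{3i-2}\otimes\ell_{3i-1}^{-1},\qquad\omega_S=\bigotimes_{i\in S}\omega_i.$$

Forgetting $\mathcal F_{3i-2}$ for all $i\in S$ defines a $(\mathbb P^1)^S$-bundle over a partial flag variety. Its relative canonical bundle is $\omega_S$. Hence $H^*(\mathrm{Fl}_n,\omega_S)$ is one-dimensional and lies in degree $|S|$.

Choose generators $c_i\in H^1(\omega_i)$. The product $\prod_{i\in S}c_i$ is nonzero, because its restriction to a fibre $(\mathbb P^1)^S$ is the Künneth product of generators of $H^1(\mathbb P^1,\mathcal O(-2))$.

If $i\in S\setminus T$, then $\omega_T\otimes\omega_S^{-1}$ has degree $-1$ on the fibres of the $\mathbb P^1$-bundle that forgets $\mathcal F_{3i-1}$. So it has no cohomology. Therefore

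$$\operatorname{RHom}\big(\omega_S[|S|],\omega_T[|T|]\big)=\begin{cases}\mathbb Q&S\subseteq T,\\0&\text{otherwise.}\end{cases}$$

Tensoring the $N$ morphisms $c_i:\mathcal O\to\omega_i[1]$, in a fixed order, gives a commutative cube on the objects $\omega_S[|S|]$. All its composites are nonzero. So these objects form a strong exceptional collection with endomorphism algebra $T_2^{\otimes N}$. This gives the embedding.

To see that it is extendable, build $\mathrm{Fl}_n$ by choosing $\mathcal F_1,\mathcal F_2,\dots$ in turn. The $j$-th step is a $\mathbb P^{n-j}$-bundle. As its relative hyperplane bundle $H_j$, take $\omega_i$ if $j=3i-1$ with $i\le N$, and take $\ell_j^{-1}$ otherwise. By the projective bundle theorem [O1], the line bundles

$$\bigotimes_{j=1}^{n-1}H_j^{a_j},\qquad0\le a_j\le n-j,$$

form a full exceptional collection when suitably ordered. This collection contains every $\omega_S$. Theorem C follows. ∎

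## 7. Proof of Theorem A

We need one known phantom. Krah [Kr, Theorem 1.1] proved that the blow-up $X$ of $\mathbb P^2_{\mathbb C}$ at ten general points has a non-full exceptional collection of 13 line bundles. It also has a full exceptional collection of length 13.

The generality condition in his proof is the vanishing of $H^0$ for finitely many line bundles. This is a nonempty Zariski-open condition, so the ten points can be chosen rational. The surface and both collections are then defined over $\mathbb Q$, and they have the same properties there. (Alternatively, one can use the exceptional triple of [LiS], which is given over $\mathbb Q$.)

Work over $\mathbb Q$. Write $D^b(X)=\operatorname{per}B$, and write the orthogonal complement of the non-full collection as $\operatorname{per}P$. Then $P$ is nonzero, smooth and proper. Additivity gives

$$\mathbb Z^{13}\cong K_0(P)\oplus\mathbb Z^{13},$$

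so $K_0(P)=0$. Hochschild homology vanishes for the same reason. These statements remain true after any field extension.

The category $\operatorname{per}(P\otimes P^{op})$ is a semiorthogonal component of $\operatorname{per}(P\otimes B^{op})$. The latter has a semiorthogonal decomposition into 13 copies of $\operatorname{per}P$. Hence $K_0(P^e)=0$.

Theorem B now gives an exceptional category over $\mathbb Q$ containing infinitely many pairwise orthogonal copies of $\operatorname{per}P$. Apply Theorem C and extend scalars to $k$. For large $N$, each category $\mathcal D$ in $(*)$ then contains pairwise orthogonal phantoms $\mathcal P_1,\mathcal P_2,\dots$.

The subcategories $\mathcal A_r=\langle\mathcal P_1,\dots,\mathcal P_r\rangle$ and their orthogonals are admissible, and

$$\mathcal A_1\subsetneq\mathcal A_2\subsetneq\cdots,\qquad\mathcal D\supsetneq\mathcal A_1^\perp\supsetneq\mathcal A_2^\perp\supsetneq\cdots.$$

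This proves (1).

For (2), apply Theorem C to $D^b(X)$. Concatenate Krah's non-full collection with a full exceptional collection of the complement of $D^b(X)$ in $\mathcal D$. The result has length $\operatorname{rank}K_0(\mathcal D)$ and is not full. ∎
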